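\documentclass[10pt,letterpaper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\title{Generic Singularities of Immersed Surfaces\\ under the Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed oriented immersed surface in $\R^3$ has arbitrarily close parallel surfaces whose mean curvature flow (MCF) has only mean convex tangent flows at the first singular time. Each tangent flow is either the round sphere with multiplicity one, or a finite union of planes and of cylinders over circles and Abresch--Langer curves. Only the initial surface is perturbed, and nothing is assumed about its entropy or about the type and multiplicity of the singularities. As an application, for a dense set of immersed surfaces every compact singularity is a round point.
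\end{abstract}

\section{Introduction}

Huisken's genericity conjecture \cite[Problem 8]{Il03} predicts that, after a small perturbation of the initial surface, MCF meets only spherical and cylindrical singularities. For embedded surfaces in $\R^3$ this is now a theorem, by work of Colding--Minicozzi \cite{CM}, Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS}, Chodosh--Choi--Schulze \cite{CCS} and Bamler--Kleiner \cite{BK}. Baldauf and Sun \cite{BS} took up the problem without embeddedness. For closed immersed plane curves, they constructed a flow with finitely many jumps which ends in an embedded circle or in a type II singularity.

In this paper we treat immersed surfaces. The singularities are modelled on \emph{shrinkers}, the solutions of
\begin{equation}\label{eq:shrinker}
H=\tfrac12\langle x,\n\rangle .
\end{equation}
Ilmanen \cite{Il95} showed that a tangent flow at the first singular time is generated by a branched immersed shrinker. This shrinker may have many components, each with multiplicity. There are many immersed shrinkers, even of genus zero \cite{Dr,DK}, and no classification is in sight. By contrast, the connected, properly immersed shrinkers with $H\ge0$ form a short list \cite{Hu93,CM}: planes, the round sphere, and the cylinders $\Gamma\times\R$, where $\Gamma$ is a circle or an Abresch--Langer curve \cite{AL}. Our main theorem says that everything outside this list can be avoided.

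Let $M$ be a closed connected oriented surface and let $F:M\to\R^3$ be an immersion. For $|s|$ small, the \emph{parallel surface} $F^s=F+s\n$ is also an immersion. Denote by $T(s)$ the first singular time of the MCF starting at $F^s$. We identify a tangent flow with its slice at time $-1$, and we disregard empty tangent flows.

\begin{thmA}
Let $F:M\to\R^3$ be as above.
\begin{enumerate}[label=\textbf{A.\arabic*},ref=A.\arabic*]
\item\label{A1} Suppose that there is $K>0$ such that
\begin{equation}\label{eq:lip}
T(s)\ge T(0)-K|s|\qquad\text{for all small }|s|.
\end{equation}
Then every tangent flow at time $T(0)$ of the MCF starting at $F$ is one of the following:
\begin{enumerate}[label=(\roman*)]
\item the round sphere of radius $2$, with multiplicity one;
\item a finite union, with integer multiplicities, of planes through the origin and rotated copies of cylinders $\Gamma\times\R$, where each $\Gamma$ is the circle of radius $\sqrt2$ or an Abresch--Langer curve.
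\end{enumerate}
\item\label{A2} The immersion $F^{s}$ satisfies the hypothesis of \ref{A1} for a dense set of small $s$.
\end{enumerate}
\end{thmA}

In particular, for a $C^\infty$-dense set of initial immersions, no tangent flow has a true branch point, a component of positive genus, or a non-flat conical end. Read in the other direction, Theorem \ref{A1} says that any such singularity makes the singular time drop faster than linearly along some sequence of parallel surfaces.

Recall that the \emph{entropy} of a surface $\Sigma$ is
\[
\lambda(\Sigma)=\sup_{x_0,\,t_0}\ \frac1{4\pi t_0}\int_\Sigma e^{-\frac{|x-x_0|^2}{4t_0}}d\mu ,
\]
and that the entropy of the initial surface bounds that of every tangent flow. The round cylinder has the same entropy as the embedded circle $\Gamma_1$, namely $\sqrt{2\pi/e}$. Baldauf and Sun \cite[Theorem A]{BS} proved that a closed shrinking curve with turning number $m$ has entropy at least $m\lambda(\Gamma_1)$. Together with Theorem A, this gives our second result.

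\begin{thmB}
There is a $C^\infty$-dense set of immersions $F:M\to\R^3$ whose MCF has the following properties at the first singular time.
\begin{enumerate}[label=\textbf{B.\arabic*},ref=B.\arabic*]
\item\label{B1} If some tangent flow is compact, then $M$ is a sphere, and the flow becomes embedded and shrinks to a round point.
\item\label{B2} If $\lambda(F)<2\lambda(\Gamma_1)\approx3.04$, then the non-planar part of every tangent flow is empty, a round sphere of multiplicity one, or a round cylinder of multiplicity one.
\end{enumerate}
\end{thmB}

Theorem \ref{B1} is the counterpart, for immersed surfaces and without jumps, of the theorem on piecewise MCF in \cite{CM}.

These results fall short of the full conjecture in the following ways. One should not expect to remove the planes from Theorem A, since already for curves a collapsing loop has a double line as its tangent flow. We do expect that Abresch--Langer cylinders and multiple cylinders can be removed, but we prove this only under the entropy bound of Theorem \ref{B2}. Their unstable variations change sign \cite{BS}, and our method uses only positive ones. Finally, we prove density rather than openness, and we stop at the first singular time.

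For embedded surfaces much more is known. Sun \cite{Su} perturbed away closed singularities of higher multiplicity, and Sz\'ekelyhidi \cite{Sz} and Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} showed that generic singularities are nondegenerate. The solution of the embedded problem rests on the avoidance principle, on weak flows through singularities, and on multiplicity one. Immersed flows can cross themselves, and their tangent flows can have higher multiplicity. Curvature can also concentrate in small minimal bubbles; see Buzano--Nguyen \cite{BN}.

We borrow two ideas from \cite{CCMS}. One is that a one-sided perturbation of a shrinker grows faster than a time translation unless $H$ has a sign. The other is to finish with Brendle's classification in genus zero \cite{Br}. Our distance estimate is a variant of the localized avoidance principle \cite{Il94} and of the separation estimate in \cite{BK}. The new point is that \eqref{eq:lip} forces an immersed flow to be locally a union of embedded flows at the parabolic scale.

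\paragraph{Outline of the Proofs.}
The flows of the parallel surfaces may cross in $\R^3$. However, they foliate an abstract flat $3$-manifold $M\times[-\sigma,\sigma]$, which is immersed in $\R^3$, and avoidance holds in this manifold. Condition \eqref{eq:lip} is invariant under parabolic rescaling if $s$ is scaled like time. So the rescaled flows come with such a thickening, with $\sigma$ fixed.

At a well chosen time, the two boundary surfaces have small total curvature near every point outside a discrete set. A covering argument then shows that the thickening is locally a union of embedded pieces. The parameter $s$ is Lipschitz in time, so the central flow inherits this property on a whole time interval. Next we use barriers to show that each non-flat sheet of the tangent flow stays a definite distance from the boundary, even at the exceptional points. Such a sheet is therefore a complete unbranched shrinker.

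If $H$ changes sign on this shrinker, its instability pushes the boundary infinitely far away. The shrinker then lies in a copy of $\R^3$ inside the limit of the thickenings, so it is embedded. It has genus zero because the thickening is a product. This contradicts Brendle's theorem and proves Theorem \ref{A1}. Theorem \ref{A2} follows by minimizing $T$ plus a penalty.

\paragraph{Organization of the Paper.}
Section \ref{S:parallel} introduces the thickening and the barriers. Section \ref{S:embedded} proves local embeddedness. Section \ref{S:limit} constructs the limit of the thickenings, and Section \ref{S:unstable} excludes the shrinkers on which $H$ changes sign. Theorems A and B are proved in Section \ref{S:generic}.

\paragraph{Notation.}
The mean curvature vector is $\vec H=-H\n$. Along a flow we write $\Box=\partial_t-\Delta$, with $\partial_t$ taken along normal trajectories; thus $\Box|x|^2=-4$. On a shrinker,
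\[
L=\Delta-\tfrac12\langle x,\nabla(\cdot)\rangle+|A|^2+\tfrac12
\]
is the linearization of the rescaled MCF, and $LH=H$ \cite{CM}. A \emph{box} is the product of an open ball in $\R^3$ and an open time interval.

\section{Properties of Parallel Flows}\label{S:parallel}

In this section we construct the thickening and prove the comparison results used later.

Fix $s_1>0$ such that $F^s$ is an immersion for $|s|\le s_1$, and let $F^s_t$ be the MCF starting at $F^s$. The function $T$ is finite and lower semicontinuous, and
\[
\Pi(p,s,t)=(F^s_t(p),t)\in\R^3\times\R
\]
is smooth on $\{t<T(s)\}$. A \emph{lift} of a map into $\R^3\times\R$ is a continuous lift through $\Pi$, and a lift of a subset is a lift of its inclusion. Let $\Lambda$ be the maximum of $|H|$ over all the initial surfaces $F^s$, and put $\delta=1/(2\Lambda)$.

\begin{lemma}\label{lem:transport}
The map $\Pi$ is a local diffeomorphism. Along a lift of a vertical line $t\mapsto(x,t)$ we have $|ds/dt|\le\Lambda$.
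\end{lemma}

\begin{proof}
Both $f=\langle\partial_sF^s_t,\n\rangle$ and $H$ solve $\Box u=|A|^2u$, and $f=1$ at $t=0$. The maximum principle gives $f\ge1$ and $|H|\le\Lambda f$. The first inequality shows that $d\Pi$ is invertible. Along a lifted vertical line, the normal component of the velocity is $f\,ds/dt-H=0$.
\end{proof}

This is the parametric form of the Lipschitz bound in time for the level set flow \cite{ES}. We call motion along lifted vertical lines \emph{transport}. Transport for time at most $\delta$ changes $s$ by at most $1/2$.

For the rest of the section, fix $\sigma$ and a time interval on which the flows with $|s|\le\sigma$ are smooth. Give
\[
X^\sigma_t=M\times[-\sigma,\sigma]\times\{t\}
\]
the flat metric pulled back by $\Pi$. It is a compact manifold whose boundary moves by MCF. Let $D=D^\sigma$ be the distance in $X^\sigma_t$ to the boundary. Then $D(z)\ge a$ if and only if the open ball of radius $a$ about $\Pi(z)$ lifts through $z$ to the interior of $X^\sigma_t$. A \emph{lifted flow} is a smooth MCF of surfaces together with a lift to $\{|s|<\sigma\}$.

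\begin{lemma}\label{lem:distance}
Let $\Phi$ be a smooth function on a lifted flow. Suppose that $\Phi=D$ at $(p,t)$, and that $\Phi\le D$ at nearby points with time at most $t$. Then at $(p,t)$,
\[
\Box\Phi\ge-\frac{|\nabla\Phi|^4}{\Phi}.
\]
\end{lemma}

\begin{proof}
Let $q\in\partial X^\sigma_t$ be a nearest point to $p$. Write $x$ and $y$ for the positions in $\R^3$ of the flow and of the boundary, and put $e=(y(q)-x(p))/\Phi$. Segments close to the one from $p$ to $q$ can be lifted until they first meet the boundary. Hence
\[
G(p',q',t')=|y(q',t')-x(p',t')|-\Phi(p',t')
\]
is nonnegative near $(p,q,t)$ for $t'\le t$, and it vanishes at $(p,q,t)$. The first order conditions are
\[
e\perp T_q,\qquad \nabla\Phi=-e^\top,\qquad \partial_t\Phi\ge\langle e,\vec H_q-\vec H_p\rangle .
\]
Choose an orthonormal basis $a_1,a_2$ of $T_p$ with $a_1\perp e$. Let $b_1=a_1$, and complete it to an orthonormal basis $b_1,b_2$ of $T_q=e^\perp$ so that the projection of $a_2$ to $e^\perp$ is $\sqrt{1-|\nabla\Phi|^2}\,b_2$. Adding the second derivatives of $G$ in the directions $(a_1,b_1)$ and $(a_2,b_2)$ gives
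\[
0\le\frac{\big(1-\sqrt{1-|\nabla\Phi|^2}\big)^2}{\Phi}+\langle e,\vec H_q-\vec H_p\rangle-\Delta\Phi .
\]
The lemma follows because $1-\sqrt{1-u}\le u$ for $0\le u\le1$.
\end{proof}

No curvature appears in this inequality. This is what allows us to use it on flows which converge only weakly.

\begin{cor}\label{cor:cubic}
Let $\psi$ be a smooth function on a compact piece of a lifted flow, and let $k>0$. Suppose that $\Box\psi<0$ and $k\psi^2|\nabla\psi|\le1/4$ wherever $\psi>0$. If $D>k\psi_+^3$ on the parabolic boundary, then $D>k\psi_+^3$ everywhere.
\end{cor}

\begin{proof}
At a first point of equality we have $\psi>0$, since $D>0$. There $\Phi=k\psi^3$ satisfies
\[
\Box\Phi<-6k\psi|\nabla\psi|^2\qquad\text{and}\qquad
\frac{|\nabla\Phi|^4}{\Phi}\le\frac{81}{16}\,k\psi|\nabla\psi|^2 .
\]
This contradicts Lemma \ref{lem:distance}.
\end{proof}

The next lemma shows that a lower bound for $D$ spreads along any flow which is close, as a set, to a smooth one.

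\begin{lemma}\label{lem:spread}
Let $(S_t)_{t\in[t_1,t_2]}$ be a smooth embedded MCF defined near a smooth path $\gamma(t)\in S_t$. For every small $\theta>0$ there are $\eta,\epsilon_0,c>0$, depending only on $S$, $\gamma$ and $\theta$, with the following property.

Let $N$ be a lifted flow which, over the tube $\{|x-\gamma(t)|\le2\theta\}$, is proper, has no boundary, and lies within distance $\eta$ of $S_t$. If $\epsilon\le\epsilon_0$ and $D\ge\epsilon$ on $N_{t_1}\cap B_{2\theta}(\gamma(t_1))$, then $D\ge c\epsilon$ on $N_t\cap B_{\theta/2}(\gamma(t))$ for all $t\in[t_1,t_2]$.
\end{lemma}

\begin{proof}
Let $d$ be the signed distance to $S_t$, and consider on $N$ the function
\[
\psi=\theta^2-|x-\gamma(t)|^2+\beta d^2 .
\]
For an ambient function, $\Box$ is the time derivative minus the trace of the Hessian over the tangent plane. Hence
\[
\Box\psi\le C_0+\beta\,(C_1\eta-2|\nabla d|^2),
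\]
with $C_0$ and $C_1$ independent of $N$. Take $\beta=50(C_0+1)$ and then take $\eta$ small. Then $\psi<1$ and $\Box\psi\le C_0+1$ everywhere, and $\psi<0$ on the side of the tube. At a point where $\psi>0$, one of the following holds.
\begin{itemize}
\item $|\nabla d|\ge1/10$. Then $\Box\psi\le0$.
\item $|x-\gamma|\le\theta/2$. Then $\psi\ge3\theta^2/4$.
\item $|\nabla d|<1/10$ and $|x-\gamma|>\theta/2$. Since $\theta$ and $\eta/\theta$ are small, $x-\gamma$ is almost tangent to $S_t$, hence almost tangent to $N_t$. Then $|\nabla\psi|\ge\theta/2$.
\end{itemize}
In each case $\Box\psi^3=3\psi^2\Box\psi-6\psi|\nabla\psi|^2\le C_2\psi^3$. Therefore
\[
\Phi=\epsilon\, e^{-(C_2+2)(t-t_1)}\psi_+^3
\]
satisfies $\Box\Phi\le-2\Phi$. If $\epsilon_0$ is small, then also $|\nabla\Phi|^4\le\Phi^2$. Initially $\Phi<D$, and Lemma \ref{lem:distance} rules out a first point of equality.
\end{proof}

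We also need ordinary barriers, in a form that produces lifts.

\begin{lemma}\label{lem:barrier}
Let $x(\cdot,t):\Omega\to\R^3$, $t\in[t_1,t_2]$, be a smooth family of immersions of a compact surface, with unit normal $\n$ and with a lift to $\{|s|<\sigma\}$. Let $w\ge0$ be a smooth function vanishing on $\partial\Omega$. Assume that:
\begin{enumerate}[label=(\roman*)]
\item $(p,h)\mapsto x+h\n$ is an immersion for $0\le h\le w$;
\item where $w>0$, the graph $x+w\n$ has normal speed strictly less than that prescribed by MCF, both measured towards increasing $h$.
\end{enumerate}
If the segments $\{x+h\n:0\le h\le w\}$ lift to $\{|s|<\sigma\}$ at time $t_1$, starting from the given lift of $x$, then they do so at all times in $[t_1,t_2]$.
\end{lemma}

\begin{proof}
Suppose that $t$ is the first time at which this fails. By compactness the segments still lift to $X^\sigma_t$, and one of them meets the boundary. This does not happen at $h=0$. It does not happen at $0<h<w$ either, because the lift is an open map there. So the graph touches the boundary from inside, for the first time. At the touching point its outward speed is at least that of the boundary, and the outward component of its mean curvature vector is at most that of the boundary. This contradicts (ii).
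\end{proof}

\section{Local Embeddedness}\label{S:embedded}

From now until the end of Section \ref{S:unstable} we assume \eqref{eq:lip}. We fix a point of $\R^3$ and scales $r_i\to0$ along which the parabolic rescalings of $F_t^0$ at that point and at time $T(0)$ converge to a tangent flow $(\nu_t)_{t<0}$.

Rescale the whole family in the same way, and replace $s$ by $s/r_i^2$. This leaves $K$ and $\Lambda$ unchanged. For large $i$ we obtain local diffeomorphisms
\[
\Pi:\X_i=M\times[-7,7]\times(-T(0)/r_i^2,\,-7K)\longrightarrow\R^3\times\R ,
\]
to which Section \ref{S:parallel} applies. We write $X^\sigma_{i,t}$ and $D_i^\sigma$ for the corresponding objects. The \emph{central flow} $\C_i=\{s=0\}\subset\X_i$ is the $i$-th rescaling of $F^0_t$.

To avoid repeated diagonal arguments, we fix a nonprincipal ultrafilter on $\mathbb N$ and take all limits along it. A statement holds \emph{for most $i$} if it holds on a set in the ultrafilter. The limit of sets $Y_i$ is the set of $y$ with $\operatorname{dist}(y,Y_i)\to0$. Countably many limits of sets or measures are always realized along one subsequence, so the usual compactness theorems apply.

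We recall the facts about flows of surfaces that we need. By Huisken's monotonicity formula \cite{Hu90}, all our flows have area at most $Cr^2$ in every ball of radius $r$. By its local version \cite[Chapter 4]{Ec}, a flow which is proper in $B_r(x)\times[t-r^2,t]$ and reaches $x$ at time $t$ satisfies
\begin{equation}\label{eq:lower}
\text{area in }B_r(x)\ge cr^2\quad\text{at all times in }[t-r^2/8,\ t-r^2/16].
\end{equation}

\begin{thm}[Ilmanen, Simon]\label{thm:ilmanen}
The following hold for surfaces in $\R^3$ with bounded genus and bounded area ratios, with constants depending only on these bounds.
\begin{enumerate}[label=(\roman*)]
\item $\int_{B_r}|A|^2\le C\int_{B_{2r}}H^2+C$. Along a closed immersed MCF, $\int_{t-r^2}^t\int_{B_r}|A|^2\le Cr^2$.
\item There is $\epsilon_1>0$ such that, if a surface is properly immersed in $B_r$ and $\int_{B_r}|A|^2\le\epsilon_1$, then each of its components over $B_{r/8}$ is embedded.
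\item Let $S_i$ be properly embedded in a ball, with $\int|\vec H+x^\perp/2|^2\to0$. Then a subsequence converges as measures to a smooth properly embedded solution $S$ of \eqref{eq:shrinker}, with locally constant integer multiplicity. If $S$ has positive genus, then so does $S_i$ for large $i$ in the subsequence.
\end{enumerate}
\end{thm}

Part (i) is \cite[Theorems 3 and 4]{Il95}. Part (ii) is Simon's lemma \cite{Si}, in the form of \cite[Theorem 10 and Corollary 11]{Il95}. Part (iii) is the content of the proofs of \cite[Theorems 1 and 2]{Il95}, which are local; see also \cite[Theorem 1.10]{BN}. For its last assertion, these references show that, away from a discrete set, compact pieces of a covering of $S$ embed in $S_i$. The covering is trivial because disjoint sheets are ordered.

By a \emph{self-similar flow} in a box we mean a smooth properly embedded MCF which is locally invariant under parabolic dilations about the origin. Such a flow is real analytic. So on each component either $H\equiv0$, or $H$ vanishes on no open set. In the second case we call the component, and each of its points, \emph{curved}.

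\begin{lemma}\label{lem:limit}
Let $O$ be a box, and let $N_i$ be an open and closed subset of $\C_i\cap\Pi^{-1}(O)$ on which $\Pi$ is injective. Then $S=\lim\Pi(N_i)$ is a self-similar flow in $O$, and the slices of $N_i$ converge as measures to those of $S$ with positive integer multiplicity. If all slices of $N_i$ have genus zero, then so do those of $S$.
\end{lemma}

\begin{proof}
Use the variables $y=x/\sqrt{-t}$ and $\tau=-\log(-t)$, in which the velocity is $v=\vec H+y^\perp/2$. The monotonicity formula gives $\iint|v|^2\to0$ on compact sets. For a test function $\phi(y)$ supported in the region under consideration,
\[
\frac d{d\tau}\int_{N_i}\phi\,e^{-|y|^2/4}=\int_{N_i}\big(\langle\operatorname{grad}\phi,v\rangle-\phi|v|^2\big)e^{-|y|^2/4}.
\]
So the limit measures are locally independent of $\tau$. By \eqref{eq:lower}, their support is $S$. Given $\tau$, choose $\tau_i\to\tau$ at which $\int|v|^2\to0$, and apply Theorem \ref{thm:ilmanen}(iii).
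\end{proof}

The following topological observation passes from the boundary of the thickening to its interior.

\begin{lemma}\label{lem:glue}
Let $\Pi:X\to\R^3$ be an immersion of a compact $3$-manifold. Let $B$ be an open ball whose boundary is transverse to $\Pi|_{\partial X}$. If $\Pi$ is injective on each component of $\partial X\cap\Pi^{-1}(B)$, then it is injective on each component $Y$ of $\Pi^{-1}(B)$.
\end{lemma}

\begin{proof}
The manifold $Y$ has finitely many boundary components. The image of each is a connected properly embedded surface, which divides $B$ into two parts. Near that boundary component, $Y$ maps to one of the two parts. Attach to $Y$, along the boundary component, a copy of the other part. The result is a connected manifold without boundary, with a proper local homeomorphism to $B$. This map is a covering, and hence a homeomorphism.
\end{proof}

\begin{prop}\label{prop:embedded}
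Let $I\subset(-\infty,-7K)$ be an open interval of length $\delta$. There are a locally finite set $E_I\subset\R^3$ and a closed set $W_I\subset\R^3$ of measure zero with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $x\notin E_I$ is the center of a ball $B$ such that, for most $i$, the map $\Pi$ is injective on every component of $\C_i\cap\Pi^{-1}(B\times I)$.
\item For each $y\notin W_I$ there is $a>0$ such that, for most $i$, we have $D^2_i\ge a$ on $\C_i\cap\Pi^{-1}(B_a(y)\times I)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{thm:ilmanen}(i), there are times $t_i\in I$ such that the boundary of $X_i=X^1_{i,t_i}$ satisfies
\[
\int_{\partial X_i}(1+|x|)^{-4}|A|^2\le C .
\]
Let $E_I$ be the set of atoms of mass at least $\epsilon_1$ of the limit of the measures $|A|^2d\mu$ on $\partial X_i$. If $x\notin E_I$, then Theorem \ref{thm:ilmanen}(ii) and Lemma \ref{lem:glue} give a ball $B$ about $x$ such that, for most $i$, every component of $X_i$ over $B$ is embedded.

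Transport to time $t_i$ takes a component of $\C_i\cap\Pi^{-1}(B\times I)$ into $\{|s|\le1/2\}$, and hence into one component of $X_i$ over $B$. Two of its points with the same image under $\Pi$ are therefore transported to the same point, so they coincide. This proves (i).

Let $W_I$ be the limit of the images of $\partial X_i$ in $\R^3$. By \eqref{eq:lower} and the area bound, a bounded part of $W_I$ is covered by $Cr^{-2}$ balls of radius $r$, for every small $r$. So $W_I$ has measure zero. If $B_{3a}(y)$ misses $W_I$, then for most $i$ a ball of radius $a$ lifts to $X_i$ through every point of $X_i$ over $B_a(y)$. Transporting these balls to any time in $I$ keeps them in $\{|s|\le3/2\}$. This proves (ii).
\end{proof}

\section{The Limit of the Thickenings}\label{S:limit}

In this section we show that the curved part of the tangent flow lifts, as a complete smooth flow, to a limit of the manifolds $\X_i$.

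Let $0<\sigma\le7$. A \emph{section of level $\sigma$} over a box $O\subset\R^3\times(-\infty,-7K)$ is a sequence of lifts $\ell_i:O\to\X_i\cap\{|s|<\sigma\}$, defined for most $i$. Let $Z^\sigma$ be the space of germs of such sections, two germs being identified if they agree for most $i$. Put $Z=Z^7$, and let $\pi:Z\to\R^3\times\R$ be the projection.

Two lifts of a connected set agree everywhere or nowhere. It follows that $Z$ is a Hausdorff manifold, that $\pi$ is a local diffeomorphism, and that each $Z^\sigma$ is open. Covering by finitely many boxes, we also see that a neighborhood of any compact subset of $Z^\sigma$ embeds in $\X_i\cap\{|s|<\sigma\}$ for most $i$, compatibly with the projections. We use these embeddings to evaluate $D_i^\sigma$ on $Z^\sigma$. On a compact set, $D_i^\sigma$ has a positive lower bound independent of $i$. Conversely, transport shows that
\begin{equation}\label{eq:box}
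\begin{gathered}
\text{a ball which lifts to }X^\sigma_{i,t}\text{ for most }i\text{ extends to a section}\\
\text{of level }\sigma'>\sigma\text{ over the times within }(\sigma'-\sigma)/\Lambda\text{ of }t .
\end{gathered}
\end{equation}
Here and below, time intervals are intersected with $(-\infty,-7K)$.

If $(\ell_i)$ is a section over $O$, then $\ell_i(O)$ is open and closed in $\Pi^{-1}(O)$. So Lemma \ref{lem:limit} applies to $\C_i\cap\ell_i(O)$. The resulting limits fit together to a closed smooth hypersurface $\N\subset Z$, which is locally a self-similar flow. Let $\N^c$ be the union of its curved components. The main result of this section is the following.

\begin{prop}\label{prop:complete}
We have $\N^c\subset Z^5$. Each component of $\N^c$ is the flow $(\sqrt{-t}\,\Sigma)_{t<-7K}$ of a smooth, connected, properly immersed shrinker $\Sigma$ with quadratic area growth. For $t<-7K$, the measure $\nu_t$ is at least the projection of the area measure of $\N^c_t$. Outside a locally finite set, every point of $\operatorname{spt}\nu_t$ lies in $\pi(\N^c_t)$ or in a plane through the origin contained in $\operatorname{spt}\nu_t$.
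\end{prop}

Fix an interval $I$ as in Proposition \ref{prop:embedded}. We first work away from $E_I$.

\begin{lemma}\label{lem:regular}
Over $(\R^3\setminus E_I)\times I$, the set $\N^c$ is contained in $Z^3$ and $\pi|_{\N^c}$ is proper. If $t\in I$ and $x\in\operatorname{spt}\nu_t\setminus E_I$, then $x$ lies in $\pi(\N^c_t)$ or in a plane through the origin contained in $\operatorname{spt}\nu_t$.
\end{lemma}

\begin{proof}
Let $x\notin E_I$ and $t\in I$, and let $B$ be as in Proposition \ref{prop:embedded}(i). By \eqref{eq:lower}, a bounded number of components of $\C_i\cap\Pi^{-1}(B\times I)$ meet a fixed compact neighborhood of $(x,t)$. Call them $N_i^1,\dots,N_i^m$. By Lemma \ref{lem:limit} they converge to self-similar flows $S^1,\dots,S^m$. Near $(x,t)$, the union of these flows is the support of the tangent flow.

Suppose that $(x,t)$ is a curved point of $S^\alpha$. Where $H\ne0$, the projection of $S^\alpha$ to $\R^3$ is a local diffeomorphism. Since $W_I$ has measure zero, there is a point $(y,t_1)\in S^\alpha$ close to $(x,t)$ with $t_1<t$ and $y\notin W_I$. Choose a path $\gamma(t')\in S^\alpha_{t'}$ which starts at $y$, passes through $x$ at time $t$, and continues for a short time. By Proposition \ref{prop:embedded}(ii) and Lemma \ref{lem:spread}, $D^2_i$ has a positive lower bound on the part of $N_i^\alpha$ over a fixed neighborhood of $(x,t)$. By \eqref{eq:box}, we obtain boxes $(x,t)\in O_2\Subset O_1$ such that
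\begin{equation}\label{eq:entry}
\text{every sequence of points of }N_i^\alpha\text{ over }O_2\text{ lies on a section of level }3\text{ over }O_1 .
\end{equation}
In particular $(x,t)\in\pi(\N^c)$.

If instead $(x,t)\in S^\alpha$ is not curved, then $H=0$ and $x^\perp=0$ nearby. So $S^\alpha_t$ contains an open piece of a plane through the origin. The whole plane lies in $\operatorname{spt}\nu_t$ by unique continuation, because this support is the image of a proper branched immersion \cite[Theorem 1]{Il95}.

Finally, let $z_k\in\N^c$ with $\pi(z_k)\to(x,t)$. Each $z_k$ is a limit of points of some $N_i^\alpha$, and after passing to a subsequence $\alpha$ is independent of $k$. Apply Lemma \ref{lem:limit} to the part of $N_i^\alpha$ in a small section through $z_k$. It shows that $S^\alpha$ contains the projection of a neighborhood of $z_k$ in $\N^c$. Hence $(x,t)$ is a curved point of $S^\alpha$. By \eqref{eq:entry}, $z_k$ lies on a section of level $3$ over $O_1$ for large $k$.

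Distinct sections have disjoint images, and by \eqref{eq:lower} each of these images contains a definite amount of the spacetime area of $\C_i$. So only finitely many sections occur, and $(z_k)$ has a convergent subsequence. Taking $(z_k)$ constant gives the inclusion in $Z^3$.
\end{proof}

Over a point of $E_I$, a curved sheet could a priori be branched, or be joined to a planar sheet by a small neck. The next lemma excludes both. It uses the fact that the points of $E_I$ do not move.

\begin{lemma}\label{lem:puncture}
Let $x_0\in E_I$ and $t_0\in I$. Let $z\in\N^c$ be such that $\pi(z)=(x,t)$ is sufficiently close to $(x_0,t_0)$ and $x\ne x_0$. Then $\overline B_{|x-x_0|}(x_0)\times(t-\delta,t+\delta)$ lifts through $z$ to $Z^5$.
\end{lemma}

\begin{proof}
Self-similarity is not used in this proof, so we translate $x_0$ to the origin. By a \emph{punctured piece} we mean the part of $\N^c$ over $(B_{b_0}\setminus\{0\})\times J$, where $b_0$ is small and $J\subset I$ is a neighborhood of $t_0$. By Lemma \ref{lem:regular}, a punctured piece lies in $Z^3$ and is proper over that set.

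\emph{Step (1): A conical lower bound.} Consider a compact family of rotations about the origin, applied to a punctured piece. Suppose that the rotated flows lift continuously to $Z^\sigma$. We claim that on a smaller punctured piece all these lifts satisfy
\begin{equation}\label{eq:cone}
D_i^\sigma\ge|x|/16
\end{equation}
for most $i$, at each point.

Fix $b>0$ small. For $t_2$ near $t_0$ and $\rho<b/16$, consider the region $\rho\le|x|\le b$, $t_2-32b^2\le t\le t_2$, and on it the function
\[
\psi=\rho^{-1/4}\Big(|x|^{1/4}-b^{1/4}\,\frac{t_2-t}{32b^2}\Big)-1 .
\]
On any MCF of surfaces, $\Box|x|^{1/4}\le-\frac1{16}|x|^{-7/4}$. Hence $\Box\psi<0$. Where $\psi>0$ we also have
\[
\rho\,\psi^2|\nabla\psi|\le\tfrac14(|x|/\rho)^{-1/4}\le\tfrac14 .
\]
We have $\psi\le0$ at the initial time and on $|x|=\rho$. On $|x|=b$ we have $\rho\psi_+^3\le\rho^{1/4}b^{3/4}$, whereas $D_i^\sigma$ has a positive lower bound there by compactness. So Corollary \ref{cor:cubic} applies with $k=\rho$ for all small $\rho$, uniformly in $t_2$ and in the rotation. Evaluating at $t=t_2$ and $|x|=16\rho$ gives \eqref{eq:cone}.

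\emph{Step (2): Spheres lift.} For $v\in\R^3$, let $R_v$ be the rotation by the angle $|v|$ about $v$. We show by induction on $j\le101$ that $(v,z)\mapsto R_v\pi(z)$ lifts continuously to $Z^{3+j/101}$, for $|v|\le j/32$ and $z$ in some punctured piece, with $(0,z)$ sent to $z$.

This is clear for $j=0$. For the next value of $j$, write $R_v=R_{v/(j+1)}R_{jv/(j+1)}$. The first factor moves a point $x$ by at most $|x|/32$. So the new point lies in the ball given by \eqref{eq:cone}, and we lift it using \eqref{eq:box}. The result is continuous by uniqueness of lifts.

Now fix $z$ in the last punctured piece, with $\pi(z)=(x,t)$. The disk $\{v\perp x,\ |v|\le\pi\}$ is mapped by $v\mapsto R_vx$ onto the sphere of radius $|x|$. This map only collapses the boundary circle. The lift is constant on that circle, since the fibers of the projection are discrete. Hence the sphere lifts through $z$ to $Z^4$.

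\emph{Step (3): Balls lift.} We may assume that $|x|^2<3\delta$. By transport, the sphere lifts to $\{|s|<9/2\}$ at all times $t'\in[t-|x|^2/3,\,t]$. The spheres of radius $\sqrt{3(t-t')}$ move inward more slowly than MCF. By Lemma \ref{lem:barrier}, the shell between the fixed sphere and the moving one lifts to the interior of $X^{9/2}_{i,t'}$ for every $t'<t$ in this interval.

Letting $t'\to t$, we find that the punctured ball lifts to $X^{9/2}_{i,t}$. The lift is a local isometry into a compact manifold, so it extends over the center. The lemma now follows from \eqref{eq:box}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:complete}]
A point of $\N^c$ over $E_I\times I$ lies in the lift given by Lemma \ref{lem:puncture} for any sufficiently close point of the same slice. With Lemma \ref{lem:regular}, this gives $\N^c\subset Z^5$.

We claim that a path $\gamma:[0,1)\to\N^c$ converges whenever its projection converges to a point $(x_0,t_0)$ with $t_0<-7K$. Choose $I$ containing $t_0$. If $x_0\notin E_I$, the claim follows from properness, because the fibers of $\pi$ are discrete. If $x_0\in E_I$, take a short tail of $\gamma$ and a point of it whose spatial distance from $x_0$ is maximal. From that point on, $\gamma$ stays in one of the lifts of Lemma \ref{lem:puncture}, so it converges.

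Apply the claim to the orbits of parabolic dilation. It shows that each component of $\N^c$ has the form $(\sqrt{-t}\,\Sigma)_{t<-7K}$. Apply it next to paths of finite length in a slice. It shows that $\Sigma$ is complete.

Compact subsets of $Z$ embed in $\X_i$, so Lemma \ref{lem:limit} gives the lower bound for $\nu_t$. In particular $\Sigma$ has quadratic area growth. A complete immersed surface with finite area and bounded mean curvature over each ball is proper, by the monotonicity formula. The last assertion of the proposition is contained in Lemma \ref{lem:regular}.
\end{proof}

\section{Instability and Mean Convexity}\label{S:unstable}

In this section we prove the following.

\begin{thm}\label{thm:convex}
Each shrinker $\Sigma$ in Proposition \ref{prop:complete} is two-sided and has $H>0$ for a suitable choice of normal.
\end{thm}

We need an eigenvalue estimate of Colding and Minicozzi \cite[Section 9]{CM}. We include a short proof, which does not use embeddedness.

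\begin{lemma}\label{lem:eigen}
Let $\Sigma$ be a connected, two-sided, properly immersed shrinker with quadratic area growth. If $H$ changes sign, then the largest Dirichlet eigenvalue of $L$ exceeds $1$ on every sufficiently large compact domain.
\end{lemma}

\begin{proof}
Otherwise the quadratic form
\[
q(u)=\int_\Sigma\big(|\nabla u|^2-(|A|^2-\tfrac12)u^2\big)e^{-|x|^2/4}
\]
is nonnegative on compactly supported functions. Let $\zeta$ be a standard cutoff function equal to $1$ on $B_R$. Since $LH=H$ and $|H|\le|x|/2$,
\[
q(\zeta H_+)=\int_\Sigma|\nabla\zeta|^2H_+^2\,e^{-|x|^2/4}\longrightarrow0\qquad\text{as }R\to\infty .
\]
The Cauchy--Schwarz inequality for $q$ then shows that $LH_+=H_+$ weakly. But $H_+$ is nonnegative, is not identically zero, and vanishes on an open set. This contradicts the strong maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $\hat\Sigma$ be $\Sigma$ if $\Sigma$ is two-sided, and its two-sided double cover otherwise. Suppose that the theorem fails. Since $\Sigma$ is curved, the strong maximum principle shows that $H$ changes sign on $\hat\Sigma$.

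By Lemma \ref{lem:eigen}, there is a smooth connected compact domain $\Omega\subset\hat\Sigma$ whose largest Dirichlet eigenvalue is $\mu>1$. We may assume that its interior contains the part of $\hat\Sigma$ over $\overline B_3$. We regard compact pieces of $\sqrt{-t}\,\hat\Sigma$ as lifted flows, and we write $D_i=D_i^6$. The constants below depend on $\hat\Sigma$, $\Omega$ and $\delta$, but not on the times chosen. The set of indices $i$ for which an estimate holds may depend on those times.

\emph{Step (1): A first lower bound.} Choose a small disk $U\subset\hat\Sigma$ on which $H\ne0$. By \eqref{eq:shrinker}, the map $(p,l)\mapsto l\,x(p)$ is a local diffeomorphism near $U\times\{1\}$.

Let $t$ be very negative. The surfaces $\sqrt{-t'}\,U$ with $|t'-t|\le\delta$ lie in $\{|s|<5\}$. Transport them to time $t$. They stay in $\{|s|<6\}$, and they fill a region of thickness comparable to $|t|^{-1/2}$. Hence $D_i\ge c|t|^{-1/2}$ on $\sqrt{-t}\,U'$, for a fixed smaller disk $U'$.

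Use this at time $2t_0$, where $t_0$ is very negative, and rescale $[2t_0,t_0]$ to $[-2,-1]$. Apply Lemma \ref{lem:spread} along finitely many chains of embedded disks joining $U'$ to the points of $\Omega$. By self-similarity, the constants do not depend on $t_0$. We obtain, for most $i$,
\begin{equation}\label{eq:first}
D_i\ge c\,|t_0|^{-1/2}\quad\text{on }\sqrt{-t_0}\,\Omega\text{ at time }t_0 .
\end{equation}

\emph{Step (2): Growth.} Let $\varphi\ge0$ be the first Dirichlet eigenfunction on $\Omega$, and fix $\mu'\in(1,\mu)$. For $\chi=\varphi+\beta\varphi^2$ we have
\[
(L-\mu')\chi=(\mu-\mu')\varphi+2\beta|\nabla\varphi|^2+\beta\big(2\mu-\mu'-|A|^2-\tfrac12\big)\varphi^2 .
\]
By the Hopf lemma, this has a positive lower bound on $\Omega$ if $\beta>0$ is small.

We work in the variables $x/\sqrt{-t}$ and $\tau=-\log(-t)$. The rescaled MCF of a small normal graph $w$ is $\partial_\tau w=Lw+O(\|w\|_{C^2}^2)$. So there is $a_0>0$ such that
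\[
w=\epsilon\,e^{\mu'(\tau-\tau_0)}\chi
\]
satisfies (i) and (ii) of Lemma \ref{lem:barrier}, for either choice of normal, as long as $\epsilon e^{\mu'(\tau-\tau_0)}\le a_0$.

In these variables \eqref{eq:first} reads $D_i\ge ce^{\tau_0}$. So we may start with $\epsilon=c'e^{\tau_0}$. The amplitude then reaches $a_0$ at
\[
\tau_1=\Big(1-\frac1{\mu'}\Big)\tau_0+\frac1{\mu'}\log\frac{a_0}{c'} .
\]
Since $\mu'>1$, we have $\tau_1\to-\infty$ as $\tau_0\to-\infty$. At time $\tau_1$, the region between the graphs of $\pm a_0\chi$ lifts. Therefore there are $a>0$ and arbitrarily large $R$ such that, for most $i$,
\begin{equation}\label{eq:second}
D_i\ge aR\quad\text{on the part of }R\hat\Sigma\text{ over }B_{3R},\text{ at time }-R^2 .
\end{equation}

\emph{Step (3): The boundary escapes.} Fix a point $z$ of the given component of $\N^c$, at a time $t_*<-7K$. On $\sqrt{-t}\,\hat\Sigma$, for $-R^2\le t\le t_*$, put
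\[
\psi=6R^2-|x|^2-5(t+R^2),\qquad k=a'R^{-5}.
\]
Then $\Box\psi=-1$. If $a'>0$ is small, depending only on $a$, then \eqref{eq:second} allows us to apply Corollary \ref{cor:cubic}. At $z$ we have $\psi\ge R^2/2$ for large $R$, so $D_i(z)\ge a'R/8$ for most $i$. Since $R$ is arbitrarily large, $D_i(z)\to\infty$.

\emph{Step (4): Topology.} By \eqref{eq:box}, there is an interval $J\ni t_*$ such that $\R^3\times J$ lifts to $Z$ through $z$. The image of this lift is open and closed in $\pi^{-1}(\R^3\times J)$. It therefore contains the connected surface $\sqrt{-t_*}\,\Sigma$. Hence $\Sigma$ is embedded, and $\hat\Sigma=\Sigma$.

Let $(\ell_i)$ be the corresponding section over $B\times J$, where $B$ is a large ball. A loop in a slice of $\C_i\cap\ell_i(B\times J)$ lies in a lifted ball. So it is contractible in $M\times[-7,7]$, and hence in $M$. Any two such loops have intersection number zero, which means that these slices have genus zero. By Lemma \ref{lem:limit}, $\Sigma$ has genus zero.

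Brendle \cite[Theorem 2]{Br} proved that a properly embedded shrinker in $\R^3$ on which any two loops have even intersection number is a plane, a round sphere or a round cylinder. On none of these does $H$ change sign, a contradiction.
\end{proof}

\section{Generic MCF of Immersed Surfaces}\label{S:generic}

We now prove the main theorems. We use the following classification of Huisken \cite{Hu93}, whose curvature assumption was removed by Colding and Minicozzi \cite[Theorem 10.1]{CM}. A connected, properly immersed shrinker in $\R^3$ with polynomial area growth and $H>0$ is the round sphere or a cylinder over a closed shrinking curve. The theorem in \cite{CM} is stated for embedded shrinkers, but embeddedness is used there only at the end, to identify the curve. By \cite{AL}, the curve covers the circle of radius $\sqrt2$ or an Abresch--Langer curve.

\begin{proof}[Proof of Theorem \ref{A1}]
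By Theorem \ref{thm:convex} and the classification, each component of $\N^c$ is generated by the round sphere or by a cylinder $\Gamma\times\R$. Each of these, and each plane through the origin, has Gaussian area at least $1$. So Proposition \ref{prop:complete} shows that $\operatorname{spt}\nu_{-1}$ is a finite union of such surfaces. Here the locally finite exceptional set is harmless, because the support has no isolated points. The multiplicity is constant on each of the surfaces, since $\nu_{-1}$ is the image measure of a proper branched immersion \cite[Theorem 1]{Il95}.

Suppose that a component of $\N^c$ is generated by the sphere. Fix $t<-7K$. A thin shell around $\sqrt{-t}\,S^2$ lifts to $Z$, and meets $\N_t$ only in that sphere. For most $i$, the slice of $\C_i$ meets the lifted shell and stays away from its boundary. As $M$ is connected, the whole slice lies in the shell, so it is embedded.

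The flow is thus embedded from some time before $T(0)$ onwards, and the tangent flow is supported on the sphere. Bamler and Kleiner \cite{BK} proved that tangent flows of closed embedded surfaces in $\R^3$ have multiplicity one. So we are in case (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A2}]
Let $[a-\epsilon,a+\epsilon]\subset(-s_1,s_1)$, and choose $K>T(a)/\epsilon$. The lower semicontinuous function $T(s)+K|s-a|$ attains its minimum over this interval at some $s_0$. At the endpoints it is larger than at $a$, so $s_0$ is an interior point. For $s$ near $s_0$, the triangle inequality gives
\[
T(s)\ge T(s_0)+K|s_0-a|-K|s-a|\ge T(s_0)-K|s-s_0| .
\]
The parallel surfaces of $F^{s_0}$ are the surfaces $F^s$, so this is \eqref{eq:lip} for $F^{s_0}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem \ref{A2}, the immersions satisfying \eqref{eq:lip} are $C^\infty$-dense. Let $F$ be one of them.

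By Theorem \ref{A1}, a compact tangent flow is the round sphere with multiplicity one. By Brakke's regularity theorem \cite{Bra}, the rescaled flows converge to it smoothly. So the surface becomes a convex embedded sphere, and it shrinks to a round point \cite{Hu84}. This proves \ref{B1}.

Now assume that $\lambda(F)<2\lambda(\Gamma_1)$. The Gaussian areas of the components of a tangent flow, counted with multiplicity, add up to at most $\lambda(F)$. An Abresch--Langer curve has turning number at least $2$. By \cite[Theorem A]{BS}, the cylinder over it has Gaussian area at least $2\lambda(\Gamma_1)$, so it cannot occur. Two round cylinders, or one round cylinder with multiplicity at least two, are excluded in the same way. This proves \ref{B2}.
\end{proof}

\end{document}
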